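# Large deviations for quantum spin systems: a local principle at every temperature, and failure of the global one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Netočný and Redig proved a large deviation principle (LDP) for one-site observables in high-temperature quantum spin systems. We treat all local observables, all positive temperatures, all dimensions and all KMS states. We show that the cumulant generating function exists near the origin and does not depend on boundary conditions. Matching large deviation bounds hold on an interval around the equilibrium values, and this interval exhausts the range of the observable as the temperature tends to infinity. Some such restriction is necessary: in dimension at least two, every faithful non-tracial product state has a local observable that violates the full LDP.

## 1. Introduction

### 1.1 Setting

Let $\mathcal A$ be the quasi-local algebra on $\mathbb Z^d$ with one-site algebra $M_q(\mathbb C)$, local algebras $\mathcal A_S$ and normalized trace $\operatorname{tr}$. Distances are in the sup norm, and $S$ always denotes a finite nonempty set.

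Fix $R\ge1$, put $Q=\{0,\dots,R\}^d$, and let $h,X\in\mathcal A_Q$ be self-adjoint of norm at most 1. Up to scaling and translation, $h$ is the energy density of an arbitrary translation-invariant finite-range potential, and $X$ is an arbitrary local observable. Write $h_x,X_x$ for the translates, $h_\Gamma,X_\Gamma$ for their sums over $x\in\Gamma$, and $\Lambda_L=\{1,\dots,L\}^d$.

For an equilibrium state $\omega$, the problem is whether the law of $L^{-d}X_{\Lambda_L}$ satisfies an LDP at speed $L^d$, and whether the limit
$$F(t)=\lim_{L\to\infty}L^{-d}\log\omega\big(e^{tX_{\Lambda_L}}\big)$$
exists. In general $F$ differs from the pressure difference
$$P(t)=\lim_{L\to\infty}L^{-d}\log\frac{\operatorname{tr}e^{-\beta h_{\Lambda_L}+tX_{\Lambda_L}}}{\operatorname{tr}e^{-\beta h_{\Lambda_L}}}.$$

An *interaction* is a family $G=(G_x)_{x\in\mathbb Z^d}$ of self-adjoint $G_x\in\mathcal A_{x+Q}$ with $\|G\|_\infty=\sup_x\|G_x\|<\infty$. Put $\|G\|_1=\sum_x\|G_x\|$. If only finitely many terms are nonzero, we call $G$ *finite* and also write $G$ for their sum. The dynamics of $G$ is denoted $\tau^G$, and a *$G$-KMS state* is a KMS state for $\tau^G$ at inverse temperature 1.

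For $\beta>0$, let $\mathcal S_L$ be the set of states that are $\beta H$-KMS for some interaction $H$ with $\|H\|_\infty\le1$ and $H_x=h_x$ whenever $x+Q\subset\Lambda_L$. This set contains every infinite-volume KMS state of the model, translation invariant or not. It also contains the Gibbs states of all finite volumes containing $\Lambda_L$, extended by the trace.

### 1.2 Previous results

- Netočný and Redig [NR] proved the LDP, analyticity of $F$ and the central limit theorem for one-site $X$ and small $\beta$. For general $X$ they treated free boundary conditions with both $\beta$ and $t$ small.
- Lenci and Rey-Bellet [LR] proved that $F(t)$ exists for general $X$ when $\beta<\beta_0$ and $|t|<t_0$. Their $t_0$ does not grow as $\beta\to0$.
- Ogata [O] proved the full LDP at all temperatures for $d=1$.
- Ogata and Rey-Bellet [OR] proved it for classical observables in asymptotically decoupled states, and for conserved observables in finite-volume Gibbs states. They identify the lack of boundary estimates as the obstacle to a general result for $d>1$.
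- De Roeck, Maes, Netočný and Schütz [DMNS] treated suitable one-site observables at low temperature, for weak perturbations of a Hamiltonian with a gapped product ground state.

The natural boundary estimate is the *weak Gibbs property*, which compares $\omega|_{\mathcal A_\Lambda}$ with the finite-volume Gibbs state up to factors $e^{o(|\Lambda|)}$. Pettinari [P] and Wesle [W] recently showed that it is false for $d=2$. To my knowledge, two questions remained open for $d\ge2$: whether any general large deviation theorem holds at low temperature, and whether the full LDP holds for all local observables at high temperature.

### 1.3 New results

Let $[x_-,x_+]$ be the set of values $\varphi(X)$ over all translation-invariant states $\varphi$. Let $\mathcal E$ be the interval of values $\varphi(X)$ over translation-invariant $\beta h$-KMS states.

**Theorem A.** *There are $c,C>0$, depending only on $d$ and $R$, such that the following holds for every $\beta>0$. Put*
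$$T=c\,\beta^{-1/(2d+1)}\quad(\beta\le1),\qquad T=c\,\beta^{-(2d+1)}\quad(\beta\ge1).$$

1. *There is a convex function $F$ on $(-T,T)$ such that, for all $L$, all $\omega\in\mathcal S_L$ and all $|t|<T$,*
$$\big|\log\omega(e^{tX_{\Lambda_L}})-L^dF(t)\big|\le C(1+\beta+|t|)L^{d-1}.$$

2. *Put $I(x)=\sup_{|t|<T}(tx-F(t))$, and let $\mathcal W$ be the interval $\bigcup_{|t|<T}\partial F(t)$. For any sequence $\omega_L\in\mathcal S_L$, the laws $\mu_L$ of $L^{-d}X_{\Lambda_L}$ in $\omega_L$ satisfy*
$$\limsup_L L^{-d}\log\mu_L(\mathcal C)\le-\inf_{\mathcal C}I,\qquad \liminf_L L^{-d}\log\mu_L(\mathcal O)\ge-\inf_{\mathcal O\cap\mathcal W}I$$
*for all closed $\mathcal C$ and open $\mathcal O$.*

3. *The zero set of $I$ is $\mathcal E$. In particular, every closed set disjoint from $\mathcal E$ has probability exponentially small in the volume.*

4. *If $x_-<x_+$, then $\mathcal E$ lies in the interior of $\mathcal W$. Moreover $\mathcal W\supset(x_-+\varepsilon_\beta,\,x_+-\varepsilon_\beta)$, where $\varepsilon_\beta=(\log q+2\beta)/T$ tends to $0$ as $\beta\to0$.*

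No uniqueness, clustering, commutativity or differentiability is assumed. In particular the lower bound covers regions of phase coexistence.

**Theorem B.** *Let $d\ge2$ and $\omega=\bigotimes_x\rho$, where the density matrix $\rho$ is invertible and not a multiple of the identity. There is a self-adjoint local $X$ such that $L^{-d}\log\omega(e^{X_{\Lambda_L}})$ does not converge. Consequently the laws of $L^{-d}X_{\Lambda_L}$ satisfy no LDP at speed $L^d$, with any rate function.*

So the main theorem of [NR], whose temperature threshold is independent of $X$, becomes false for general local $X$. It fails for independent spins in a field at every $\beta>0$, and one cannot take $T=\infty$ in Theorem A.

We do not extend the analyticity and central limit statements of [NR]. They are false in the generality of Theorem A, as the low-temperature Ising model shows. We do not claim that the exponents in $T$ are optimal. In Theorem B the range of $X$ depends on $\rho$.

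The main new tool is Proposition 4. It shows that boundary terms are negligible when tested against slowly varying weights, even where the weak Gibbs property fails. In Sections 2–5, all constants depend only on $d$ and $R$.

## 2. Preliminaries

### 2.1 Short imaginary times

Put $n=|Q|$ and $g_0=1/(4n^2)$. The first lemma is classical [BR, §6.2.1].

**Lemma 1.** *Let $\|G\|_\infty\le g\le g_0$ and $A\in\mathcal A_S$. Then $\tau_z^G(A)$ extends analytically to $|z|\le1$, where*
$$\|\tau^G_z(A)\|\le e^{4ng|S|}\|A\|.$$
*For $|S|\le n$ this is at most $3\|A\|$. If $G,G'$ are finite and $\|G\|_\infty,\|G'\|_\infty\le g_0$, then $\|e^{G'}e^{-G}\|\le e^{3\|G'-G\|_1}$.*

*Proof.* At most $n|S|$ terms of $G$ meet $S$, and each commutator adds at most $n$ sites. Hence
$$\|\mathrm{ad}_G^kA\|\le\|A\|(2gn)^k\prod_{j=0}^{k-1}(|S|+jn).$$
The Taylor series is therefore bounded by $\|A\|(1-2gn^2)^{-|S|/n}\le\|A\|e^{4ng|S|}$.

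For the last claim put $G^u=G+u(G'-G)$, and apply Gronwall's inequality to
$$\partial_ue^{G^u}=\Big(\int_0^1e^{sG^u}(G'-G)e^{-sG^u}ds\Big)e^{G^u}.\qquad\square$$

Call a positive invertible $a\in\mathcal A$ **$\kappa$-tame** if
$$\|a^uAa^{-u}\|\le2e^{\kappa|S|}\|A\|\qquad\text{for all }u\in[0,1],\ S,\ A\in\mathcal A_S.$$

**Lemma 2.** *Let $K,K'$ be finite interactions with $\|K\|_\infty,\|K'\|_\infty\le1$. Let $f(y)=e^{\alpha y-\lambda|y-y_0|}$, where $\lambda\ge0$ and $\gamma=|\alpha|+\lambda\le g_0$. Then $f(K)$ is $4n\gamma$-tame, and*
$$\|f(K)f(K')^{-1}\|\le2e^{3\gamma\|K-K'\|_1}.$$

*Proof.* We have $f=\min(f_+,f_-)$, where $f_\pm(y)=e^{\alpha y\pm\lambda(y-y_0)}$. Let $\Pi_\pm$ be complementary spectral projections of $K'$ on which $f=f_\pm$. Then
$$f(K)Af(K')^{-1}=\sum_\pm\big[f(K)f_\pm(K)^{-1}\big]\,e^{(\alpha\pm\lambda)K}Ae^{-(\alpha\pm\lambda)K'}\,\Pi_\pm ,$$
and the bracketed factors are contractions. Apply Lemma 1, once with $K'=K$ and once with $A=1$. Finally, $f^u$ has the same form as $f$, with parameters $u\alpha,u\lambda$. $\square$

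### 2.2 Standard facts on KMS states

The following facts are in [A], [BR, §§5.3–5.4] and [DJP].

Represent a $G$-KMS state by a cyclic vector $\Omega$, not necessarily normalized. The representation is faithful because $\mathcal A$ is simple, and $\Omega$ is separating for $\mathcal A''$. Let $\Delta,J$ be its modular operator and conjugation. Define right multiplication by $\xi B=JB^*J\xi$. It has norm $\|B\|$ and commutes with left multiplication.

**(K1)** The map $z\mapsto\Delta^zA\Omega$ is continuous on $0\le\operatorname{Re}z\le\frac12$, holomorphic inside, and bounded by $\|A\|\|\Omega\|$. Moreover
$$\Delta^{s+iy}A\Omega=\Delta^s\tau^G_{-y}(A)\Omega,\qquad \Delta^{1/2}A\Omega=\Omega A.$$

**(K2)** For a finite interaction $V$, Araki's perturbed vector $\Omega_V$ is cyclic and separating, has the same $J$, and represents a $(G+V)$-KMS state. One has $(\Omega_V)_{V'}=\Omega_{V+V'}$ and
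$$\frac{d}{dw}\Big|_{w=0}\Omega_{wV}=-\int_0^{1/2}\Delta^sV\Omega\,ds.$$

**(K3)** Suppose every term of $G$ is supported either inside or outside a finite set $\Lambda$. Then a $G$-KMS state restricts on $\mathcal A_\Lambda$ to the Gibbs state of the terms inside $\Lambda$.

For finite $G$ we may take $\Omega=e^{-G/2}$ in $L^2(\mathcal A,\operatorname{tr})$. Then $\Omega_V=e^{-(G+V)/2}$, and both multiplications are the ordinary ones.

## 3. A real-time estimate

The next lemma is a form of the Lieb–Robinson bounds with exponential-in-volume tails of McDonough, Yin, Lucas and Zhang [MYLZ]. We need it for arbitrary supports, so we give a proof.

The input is the ordinary Lieb–Robinson bound [NOS], combined with Duhamel's formula. It gives constants $C,v$ with the following property. If finite interactions $G,G'$ have sup norm at most 1, and $G_z=G'_z$ for $|z-x|\le r$, then
$$\|\tau_u^G(B)-\tau_u^{G'}(B)\|\le C\|B\|e^{v|u|/2-r}\qquad(B\in\mathcal A_{x+Q}).\tag{1}$$

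**Lemma 3.** *There are $C_0,r_0$ with the following property. Let $r\ge r_0$ be an integer and $r^{-3d}\le\kappa\le r^{-d}$. Let $p$ be a continuous seminorm on $\mathcal A$ such that $p(A)\le e^{\kappa|S|}\|A\|$ for all $S$ and $A\in\mathcal A_S$. If $\|G\|_\infty|y|\le r/v$, then*
$$p(\tau_y^G(A))\le e^{C_0r^d\kappa|S|}\|A\|\qquad(A\in\mathcal A_S).$$

*Proof.* By continuity and scaling, assume that $G$ is finite, $\|G\|_\infty\le1$, $0\le y\le r/v$ and $\|A\|=1$. Take $r_0\ge R$.

*Expansion.* Partition $\mathbb Z^d$ into cells $rj+\{0,\dots,r-1\}^d$, indexed by $j\in\mathbb Z^d$. Distances between cells refer to their indices, and cells at distance at most 1 are *adjacent*. Assign $G_x$ to the cell containing $x$. Terms assigned to non-adjacent cells commute. For a set $E$ of cells, let $G[E]$ consist of the terms assigned to $E$.

Let $N$ be the set of cells within distance 2 of a cell meeting $S$, so that $|N|\le5^d|S|$. For finite $E\subset N^c$ put
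$$A_E=\sum_{E'\subset E}(-1)^{|E\setminus E'|}\,\tau_y^{G[N\cup E']}(A).$$
Möbius inversion gives the finite sum $\tau_y^G(A)=\sum_EA_E$. The operator $A_E$ is supported on at most $(2r)^d(|N|+|E|)$ sites.

Call $E$ *attached* if each of its connected components is adjacent to $N$. If some component is not adjacent to $N$, its terms do not affect the evolution of $A$. Thus $A_E=0$ unless $E$ is attached.

*Size of $A_E$.* Choose $E_0\subset E$ with $|E_0|\ge5^{-d}|E|$ and mutual distances at least 5. Fix $E'\setminus E_0$, and let $\sigma\in\{0,1\}^{E_0}$ be the indicator of $E'\cap E_0$. Write
$$G[N\cup E']=Z+W,\qquad Z=\sum_{j\in E_0}Z_j(\sigma_j),$$
where $Z_j(\sigma_j)$ collects the terms in cells within distance 1 of $j$. Then $W$ does not depend on $\sigma$. The $Z_j$ commute with each other and with $A$.

Let $W_j$ be the part of $W$ in cells at distance exactly 2 from $j$. Every other term of $W$ commutes with $Z_j$. Therefore
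$$e^{iuZ}We^{-iuZ}=W^0(u)+\sum_{j\in E_0}\sigma_j\delta_j(u),\tag{2}$$
where $W^0(u)$ does not depend on $\sigma$, and
$$\delta_j(u)=\tau_u^{Z_j(1)}(W_j)-\tau_u^{Z_j(0)}(W_j).$$
By (1), $\|\delta_j(u)\|\le C(5r)^de^{-r/2}$ for $0\le u\le y$.

The unitary $U_\sigma(u)=e^{iu(Z+W)}e^{-iuZ}$ has the time-dependent generator (2), and
$$\tau_y^{Z+W}(A)=U_\sigma(y)AU_\sigma(y)^*.$$
Use the right side of (2) as generator to define unitaries $U_\sigma$ for all $\sigma\in[0,1]^{E_0}$. The alternating sum of $U_\sigma AU_\sigma^*$ over $\{0,1\}^{E_0}$ is then the integral over this cube of the mixed derivative $\prod_j\partial_{\sigma_j}(U_\sigma AU_\sigma^*)$.

By Duhamel's formula, this derivative is a sum of time-ordered integrals, one for each ordering of $E_0$. Each integrand contains every commutator $i[\delta_j,\cdot\,]$ once, separated by isometries. So its norm is at most
$$\prod_{j\in E_0}2\int_0^y\|\delta_j(u)\|\,du\le e^{-r|E_0|/3}$$
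if $r_0$ is large. Summing over $E'\setminus E_0$ gives $\|A_E\|\le(2e^{-5^{-d}r/3})^{|E|}$.

*Summation.* Since $\kappa(2r)^d\le2^d$, we obtain
$$p(\tau^G_y(A))\le e^{\kappa(2r)^d|N|}\sum_{E\text{ attached}}\theta^{|E|},\qquad\theta=2e^{2^d-5^{-d}r/3}.$$
Declare cells outside $N$ open independently with probability $2\theta$. For large $r_0$, the union of the open clusters adjacent to $N$ equals a given attached $E$ with probability at least
$$(2\theta)^{|E|}(1-2\theta)^{3^d(|N|+|E|)}\ge\theta^{|E|}(1-2\theta)^{3^d|N|}.$$
These events are disjoint, so $\sum_E\theta^{|E|}\le e^{4\cdot3^d\theta|N|}$. For large $r_0$ we also have $4\cdot3^d\theta\le r^{-2d}\le\kappa r^d$. The lemma follows with $C_0=5^d(2^d+1)$. $\square$

## 4. Boundary terms at arbitrary temperature

**Proposition 4.** *There are $c_1,C>0$ with the following property. Let $G,G'$ be interactions with $V=G'-G$ finite, let $\Omega$ represent a $G$-KMS state, and let $a,b\in\mathcal A$ be positive and invertible. Assume one of the following.*

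*(i) For some $g\ge1$, we have $\|G\|_\infty,\|G'\|_\infty\le g$, and $a,b$ are $c_1g^{-(2d+1)}$-tame.*

*(ii) We have $\|G\|_\infty,\|G'\|_\infty\le g_0$ and $b=1$.*

*Then*
$$\big|\log\|a\Omega_Vb\|-\log\|a\Omega b\|\big|\le C\|V\|_1 .$$

Case (ii) is the known high-temperature estimate [LR]. Case (i) is new.

*Proof.* It suffices to show that
$$\|a(\Delta^sA\Omega)b\|\le C\|A\|\,\|a\Omega b\|\qquad(0\le s\le\tfrac12,\ A\in\mathcal A_{x+Q}).\tag{3}$$
Indeed, for $w\in[0,1]$ the interaction $G+wV$ obeys the same norm bound as $G$, so (3) applies to $\Omega_{wV}$ as well. By (K2), the derivative of $\log\|a\Omega_{wV}b\|$ is then at most $C\|V\|_1$ in absolute value.

In case (ii), Lemma 1 and analytic continuation from the line $\operatorname{Re}z=\frac12$ give $\Delta^sA\Omega=\Omega\,\tau^G_{i(s-1/2)}(A)$. This yields (3) with $C=3$.

In case (i) we use a continuity argument.

*Parameters.* Put $r=\lceil C_1g^{1+1/(2d)}\rceil$ and $Y=r/(vg)$. With $\zeta=C_1g^{1/(2d)}\ge C_1$, we have $Y\ge\zeta/v$ and $r\le2\zeta^{2d+1}$. So a large constant $C_1$ ensures, for all $g\ge1$,
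$$r\ge r_0,\qquad r^d\ge4C_0,\qquad4C_0e^{-\pi Y}\le\tfrac14r^{-d}.\tag{4}$$
Put $\kappa=r^{-2d}/(4C_0)$, which lies in $[r^{-3d},r^{-d}]$. For a small constant $c_1$ we have $\kappa\ge c_1g^{-(2d+1)}$, so $a$ and $b$ are $\kappa$-tame.

*The quantity to be bounded.* For $u\in[0,1]$ and $0\le\operatorname{Re}z\le\frac12$, define continuous seminorms
$$p_{u,z}(A)=\frac{\|a^u(\Delta^zA\Omega)b^u\|}{2\|a^u\Omega b^u\|}.$$
Put
$$m(u)=\sup\Big\{\frac{\log p_{u,s}(A)}{|S|}:\ 0\le s\le\tfrac12,\ \ S,\ \ A\in\mathcal A_S,\ \|A\|=1\Big\}.$$
By (K1), $m(0)\le0$, and taking $A=1$ shows $m(u)>-\infty$. Each $\log p_{u,s}(A)$ is Lipschitz in $u$ with constant $2(\|\log a\|+\|\log b\|)$. Hence $m$ is finite and continuous.

*Claim: if $m(u)\le r^{-d}$, then $m(u)\le\frac12r^{-d}$.*

Fix $A\in\mathcal A_S$ of norm 1, and consider $\phi(z)=|S|^{-1}\log p_{u,z}(A)$ on the rectangle
$$\{z=s+iy:\ 0\le s\le\tfrac12,\ |y|\le Y\}.$$
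The logarithm of the norm of a holomorphic vector function is subharmonic. So $\phi$ is subharmonic inside the rectangle, and it is upper semicontinuous up to the boundary. By (K1),
$$p_{u,s+iy}(A)=p_{u,s}(\tau^G_{-y}(A)).$$

Since $m(u)\le r^{-d}$, Lemma 3 applies to every $p_{u,s}$ with parameter $r^{-d}$. It gives $\phi\le C_0$ on the whole rectangle.

On the vertical sides we do better. For $B\in\mathcal A_{S'}$,
$$a^u(B\Omega)b^u=(a^uBa^{-u})\,(a^u\Omega b^u),\qquad a^u(\Omega B)b^u=(a^u\Omega b^u)\,(b^{-u}Bb^u).$$
By tameness, applied to $B$ and to $B^*$, both $p_{u,0}(B)$ and $p_{u,1/2}(B)$ are at most $e^{\kappa|S'|}\|B\|$. Lemma 3 with parameter $\kappa$ now gives $\phi\le C_0r^d\kappa=\frac14r^{-d}$ on both vertical sides.

The harmonic function
$$\tfrac14r^{-d}+2C_0\cos\big(\pi(s-\tfrac14)\big)\frac{\cosh\pi y}{\cosh\pi Y}$$
therefore dominates $\phi$ on the boundary, and hence everywhere. At $y=0$ it is at most $\frac14r^{-d}+4C_0e^{-\pi Y}\le\frac12r^{-d}$, by (4). This proves the claim.

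The continuous function $m$ starts at or below $0$ and takes no value in $(\frac12r^{-d},r^{-d}]$. Thus $m(1)\le1$, which gives (3) with $C=2e^n$. $\square$

## 5. Proof of Theorem A

### 5.1 Comparison with independent blocks

Put $D=2d+1$ and $c_2=\min(g_0,c_1/(4n))$. Call a pair $(t,\lambda)$ with $\lambda\ge0$ *admissible* if
$$\text{(I)}\quad|t|+\lambda\le c_2(1+\beta)^{-D}\qquad\text{or}\qquad\text{(II)}\quad\beta+\lambda\le c_2(1+|t|)^{-D}.$$

If the constant $c$ in Theorem A is small and $|t|<T$, then $(t,\lambda)$ is admissible for all sufficiently small $\lambda\ge 0$. To see this, put $t_1=c_22^{-D}$ and take $c\le t_1$. If $\beta\ge1$, or if $\beta\le1$ and $|t|<t_1$, then (I) holds strictly at $\lambda=0$. Otherwise $\beta(1+|t|)^D<(c(1+1/t_1))^D$, and the right side is at most $c_2$ for small $c$.

For $\ell\ge1$ let $\Gamma_\ell=\{x:x+Q\subset\Lambda_\ell\}$. Let $\xi_\ell$ be a random variable with the law of $X_{\Gamma_\ell}$ in the Gibbs state of $\beta h_{\Gamma_\ell}$, and put
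$$F_\ell(t)=\ell^{-d}\log\mathbb Ee^{t\xi_\ell}.$$

**Lemma 5.** *Let $(t,\lambda)$ be admissible, $y_0\in\mathbb R$ and $f(y)=e^{ty-\lambda|y-y_0|}$. Let $\ell\le L$ and $k=\lfloor L/\ell\rfloor$, and let $\Sigma$ be a sum of $k^d$ independent copies of $\xi_\ell$. For every $\omega\in\mathcal S_L$,*
$$\big|\log\omega(f(X_{\Lambda_L}))-\log\mathbb Ef(\Sigma)\big|\le C(1+\beta+|t|)\,\mathfrak e,\qquad \mathfrak e=L^d\Big(\frac1\ell+\frac{L-k\ell}L\Big).$$

*Proof.* Place $k^d$ disjoint translates of $\Lambda_\ell$ in $\Lambda_L$. Let $\Gamma$ be the set of $x$ for which $x+Q$ lies in one of them. Put $K=X_{\Lambda_L}$ and $K'=X_\Gamma$.

Let $\omega$ be $\beta H$-KMS as in the definition of $\mathcal S_L$, with vector $\Omega$. Obtain $H'$ from $H$ by deleting every $H_x$ such that $x\notin\Gamma$ and $x+Q$ meets $\Lambda_L+Q$. Both $\|H-H'\|_1$ and $\|K-K'\|_1$ are at most
$$(L+2R)^d-k^d(\ell-R)_+^d\le C\mathfrak e .$$

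Let $\omega'$ be the state of the vector $\Omega_{\beta(H'-H)}$. By (K3), it restricts on $\Lambda_L+Q$ to the Gibbs state of $\beta h_\Gamma$. Hence $\omega'(f(K'))=\mathbb Ef(\Sigma)$.

Write $\approx$ when the logarithms of two numbers differ by at most $C(1+\beta+|t|)\mathfrak e$, and note that $\mathfrak e\ge1$. We show
$$\omega(f(K))\approx\omega'(f(K))\approx\omega'(f(K')).$$

For the first relation, apply Proposition 4 to $\beta H$ and $\beta H'$ with $b=1$. Use it once with $a=f(K)^{1/2}$, and once with $a=1$ for the normalization. Under (I), hypothesis (i) holds with $g=1+\beta$, by Lemma 2. Under (II), hypothesis (ii) holds.

Under (I), the second relation follows from the norm bound of Lemma 2 for $f^{1/2}$, applied in both directions.

Under (II), put $a_K=e^{-\lambda|K-y_0|/2}$ and $b=e^{-\beta h_\Gamma/2}$. In $L^2(\mathcal A,\operatorname{tr})$,
$$\omega'(f(K))=\|a_Ke^{tK/2}b\|^2/\|b\|^2,$$
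and likewise for $K'$. By Lemma 2, $a_K$ and $b$ satisfy hypothesis (i) with $g=1+|t|$. Apply Proposition 4 to $G=-tK$ and $G'=-tK'$, and then Lemma 2 to compare $a_K$ with $a_{K'}$:
$$\|a_Ke^{tK/2}b\|\approx\|a_Ke^{tK'/2}b\|\approx\|a_{K'}e^{tK'/2}b\|.\qquad\square$$

### 5.2 Proof of (1)

Take $\lambda=0$ and write $C'=C(1+\beta+|t|)$. Lemma 5 with $\ell=L$ gives
$$|\log\omega(e^{tX_{\Lambda_L}})-L^dF_L(t)|\le C'L^{d-1}.$$
Comparing this with Lemma 5 for $L=k\ell$ gives $|F_{k\ell}(t)-F_\ell(t)|\le2C'/\ell$. Passing through $F_{\ell\ell'}$, we get
$$|F_\ell(t)-F_{\ell'}(t)|\le2C'(1/\ell+1/\ell').$$
So $F_\ell$ converges on $(-T,T)$ to a convex function $F$, with $|F_\ell(t)-F(t)|\le2C'/\ell$. This proves (1).

### 5.3 Proof of (2)

The measures $\mu_L$ are supported in $[-1,1]$. The upper bound therefore follows from (1) by the exponential Chebyshev bound for compact sets [DZ, Theorem 4.5.3].

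For the lower bound, let $x\in\partial F(t)$ with $|t|<T$, so that $I(x)=tx-F(t)$. Choose $\lambda>0$ with $(t,\lambda)$ admissible and $|t|+\lambda<T$. Put $f_L(y)=e^{ty-\lambda|y-xL^d|}$.

Fix $\ell$. By Cramér's theorem, $L^{-d}\Sigma$ satisfies an LDP whose rate function is the Legendre transform $F_\ell^*$. Varadhan's lemma and the minimax theorem give
$$\lim_LL^{-d}\log\mathbb Ef_L(\Sigma)=\sup_y\min_{|s|\le\lambda}\big[ty+s(y-x)-F_\ell^*(y)\big]=\min_{|s|\le\lambda}\big[F_\ell(t+s)-sx\big].$$
As $\ell\to\infty$, the right side tends to $\min_{|s|\le\lambda}[F(t+s)-sx]$. This equals $F(t)$, because $x\in\partial F(t)$. Using Lemma 5, with first $L\to\infty$ and then $\ell\to\infty$, we obtain
$$\lim_LL^{-d}\log\omega_L(f_L(X_{\Lambda_L}))=F(t).\tag{5}$$

For $\varepsilon>0$,
$$\omega_L(f_L(X_{\Lambda_L}))\le e^{L^d(tx+|t|\varepsilon)}\mu_L\big((x-\varepsilon,x+\varepsilon)\big)+e^{-\lambda\varepsilon L^d}\omega_L(e^{tX_{\Lambda_L}}).$$
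By (1) and (5), the last term is exponentially smaller than the left side. Hence
$$\liminf_LL^{-d}\log\mu_L\big((x-\varepsilon,x+\varepsilon)\big)\ge-I(x)-|t|\varepsilon.$$
Letting $\varepsilon\to0$ proves the lower bound.

### 5.4 Proof of (3)

We use the Gibbs variational principle. Its maximizers are exactly the translation-invariant KMS states, and they are the tangent functionals to the pressure ([BR, §6.2], [I]). In particular $\mathcal E=\partial P(0)$. The zero set of $I$ is $\partial F(0)$, and $F\ge P$ by the Golden–Thompson inequality. It remains to show $F'(0+)\le P'(0+)$, since the left derivative is handled by replacing $X$ with $-X$.

Work on $\Lambda_\ell$. Let $N=\ell^d$ and $K=X_{\Gamma_\ell}$, and let $\varrho$ be the Gibbs density matrix of $\beta h_{\Gamma_\ell}$. For $t>0$ put
$$\sigma=e^{-NF_\ell(t)}\,e^{tK/2}\varrho\,e^{tK/2}.$$
This is a density matrix with $\operatorname{Tr}\sigma K=NF_\ell'(t)$.

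Let $\delta=g_0/(1+\beta)$ and $\alpha=1/(1-2\delta)>1$. By Lemma 1, the operator
$$M=\varrho^{-\delta}e^{tK/2}\varrho^{\delta}=\exp\big(\tfrac t2\varrho^{-\delta}K\varrho^\delta\big)$$
has norm at most $e^{3tN/2}$. Since $F_\ell(t)\ge-t$, the Schatten $\alpha$-norm satisfies
$$\|\varrho^{-\delta}\sigma\varrho^{-\delta}\|_\alpha=e^{-NF_\ell(t)}\|M\varrho^{1/\alpha}M^*\|_\alpha\le e^{4tN}.$$
The relative entropy is at most the sandwiched Rényi divergence of order $\alpha>1$ [MDSFT]. That is,
$$S(\sigma\|\varrho)\le\frac1{2\delta}\log\|\varrho^{-\delta}\sigma\varrho^{-\delta}\|_\alpha\le\frac{2tN}\delta .$$

For $s>0$, the finite-dimensional variational principle gives
$$s\operatorname{Tr}\sigma K\le S(\sigma\|\varrho)+\log\operatorname{Tr}e^{\log\varrho+sK}.$$
By convexity $F_\ell(t)/t\le F_\ell'(t)$. Letting $\ell\to\infty$, we find for $0<t<T$
$$\frac{F(t)}t\le\frac{2t/\delta+P(s)}s .$$
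Now let $t\downarrow0$ and then $s\downarrow0$.

### 5.5 Proof of (4)

By convexity and $F\ge P$, the interval $\mathcal W$ contains $[-P(-t)/t,\,P(t)/t]$ for every $0<t<T$. Entropy densities lie in $[0,\log q]$, so the variational principle gives
$$P(\pm t)\ge\pm tx_\pm-\log q-2\beta .$$
Letting $t\uparrow T$ proves the second assertion.

For the first assertion it suffices, by symmetry, to show that $P(t)>tP'(0+)$ for $t>0$. This is the classical strict convexity of the pressure, and we recall the argument.

Suppose $P(t)=tP'(0+)$, and take a translation-invariant $\beta h$-KMS state $\varphi$ with $\varphi(X)=P'(0+)$. By the variational principle, $\varphi$ is also $(\beta h-tX)$-KMS. By (K1) the two dynamics coincide, so $\sum_x[X_x,A]=0$ for every local $A$.

Thus $X_{\Lambda_L}$ commutes with the algebra of $\{y:y-Q\subset\Lambda_L\}$, and equals its own normalized partial trace over that set. It follows that $X_{\Lambda_L}=L^d\operatorname{tr}(X)+O(L^{d-1})$ in norm, so $x_-=x_+$. This completes the proof of Theorem A. $\square$

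## 6. Proof of Theorem B

It suffices to treat $d=2$. In higher dimensions we use the same $X$, and $\omega(e^{X_{\Lambda_L}})$ factorizes over $L^{d-2}$ identical planes.

The observable will generate a constrained dynamics of heights on trees. A tree can pass from height 0 to height 5 only if it spans the box exactly, which is a congruence condition on $L$. When it does, all its vertices can make the passage in imaginary time of order 1, at bounded cost per vertex. The use of branching trees for this last purpose is due to Bouch [B], and also underlies [P] and [W].

### 6.1 The observable

Label an eigenbasis of $\rho$ by $0,\dots,q-1$, so that the eigenvalues satisfy $p_0>p_1$. Product basis vectors are called *configurations*. The probability $p(\cdot)$ of a word or a finite configuration is the product of the corresponding eigenvalues.

**Code words.** Let $m\ge27$ and $\ell=2m$. Consider words $0^m1w1$ of length $\ell$, with $w\in\{0,1\}^{m-2}$.

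Occurrences of such words at different positions cannot overlap. Indeed, a prefix of length at most $m$ consists of zeros, while every suffix ends in 1. A longer prefix begins with $0^m$, while a proper suffix of length greater than $m$ has a 1 among its first $m$ letters.

Choose 30 distinct such words, the *code words*, indexed by
$$\text{a type in }\{\mathsf{west},\mathsf{south},\mathsf{trunk},\mathsf{root},\mathsf{tip}\}\quad\text{and}\quad\text{a height in }\{0,\dots,5\}.$$
For height 0, choose $w$ with exactly one 1. For positive heights, choose $w$ with exactly one 0. The probabilities of these two kinds of code word are $e^{-\zeta}$ and $e^{-\zeta-B}$, for some $\zeta$, where
$$B=(m-4)\log(p_0/p_1).$$

A *vertex* of a configuration is a site $x$ at which a code word begins, read in the direction $e_1$. It has a type and a height $\eta(x)$. Since code words cannot overlap, replacing one code word by another changes neither the vertex set nor any other code word.

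**Edges.** Order the heights by
$$\eta\preceq\eta'\iff\eta=\eta',\ \text{ or }\ \eta'\text{ is odd and }|\eta-\eta'|=1.$$
This is the zigzag $0\prec1\succ2\prec3\succ4\prec5$. It is transitive, and comparable heights differ by at most 1.

The *parent site* of a vertex $x$ is $x-e_2$ for type $\mathsf{south}$, and $x-\ell e_1$ for types $\mathsf{west}$, $\mathsf{trunk}$ and $\mathsf{tip}$. A $\mathsf{root}$ has none. Draw an edge from $x$ to its parent site $y$ if $y$ is a vertex and $\eta(x)\preceq\eta(y)$.

Each finite component of this graph is a tree with a unique top vertex, which has no outgoing edge. By transitivity, every height in the component is $\preceq$ the height of the top vertex. Hence
$$\text{any two heights in a finite component differ by at most }2.\tag{6}$$

**Moves.** A vertex is *active* if both of the following hold.

- (a) It is a $\mathsf{root}$, or it has an outgoing edge.
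- (b) If it is a $\mathsf{root}$ or a $\mathsf{trunk}$, it receives an edge from a $\mathsf{trunk}$ or a $\mathsf{tip}$.

A *move* at an active vertex changes its height by $\pm1$, keeps its type, and is required to leave the edge set unchanged. Moves preserve vertices, types, edges and activity, so the reverse of a move is a move. Whether a change at $x$ is a move depends only on a bounded neighbourhood of $x$.

Let $M_x^\theta$ be the $0$–$1$ matrix of moves at $x$ when $x$ has type $\theta$. It is a self-adjoint local operator. Let $V_x$ be the diagonal operator equal to $\zeta+B\,\mathbf 1_{\eta(x)=5}$ if $x$ is a vertex, and to $0$ otherwise. Define
$$X=V_0+M_0^{\mathsf{west}}+M_0^{\mathsf{south}}+M_0^{\mathsf{trunk}}+\big(M_0^{\mathsf{root}}-M_{e_1}^{\mathsf{root}}\big)+\big(M_0^{\mathsf{tip}}-M_{-e_1}^{\mathsf{tip}}\big).$$

The last two brackets telescope when summed over $\Lambda_L$. Thus $X_{\Lambda_L}=\sum_{x\in\Lambda_L}V_x+M$, where $M$ is the signed matrix of the following *permitted* moves in rows $1,\dots,L$.

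| Type | Columns with sign $+$ | Column with sign $-$ |
|---|---|---|
| $\mathsf{west},\mathsf{south},\mathsf{trunk}$ | $1,\dots,L$ | none |
| $\mathsf{root}$ | $1$ | $L+1$ |
| $\mathsf{tip}$ | $L$ | $0$ |

Choose a box $\Lambda^+\supset\Lambda_L$ containing the supports of all these terms, with $|\Lambda^+\setminus\Lambda_L|=O(L)$. Extend configurations on $\Lambda^+$ by zeros, so that they have finitely many vertices. Then
$$\omega(e^{X_{\Lambda_L}})=\sum_\sigma p(\sigma)\,\langle\sigma|e^{X_{\Lambda_L}}|\sigma\rangle,\tag{7}$$
and every summand is positive. The *class* of $\sigma$ is the set of configurations reachable from it by permitted moves. It spans an invariant subspace for $X_{\Lambda_L}$.

### 6.2 Upper bound when $L\not\equiv1\pmod\ell$

We claim that every component contains a vertex that is inactive or is in a position not permitted for its type. Otherwise the top vertex is a $\mathsf{root}$, by (a), and lies in column $1$ or $L+1$. Following (b) to the right leads to a $\mathsf{tip}$, which lies in column $L$ or $0$. The tip's column exceeds the root's by a positive multiple of $\ell$. This forces $\ell\mid L-1$, a contradiction.

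Such a vertex keeps its height throughout the class. By (6), every height therefore varies by at most 4 within a class. In particular a vertex of height 0 never reaches height 5.

Let $c_x$ be the code word of $\sigma$ at a vertex $x$. We conclude that $V_x\le-\log p(c_x)$ on the whole class of $\sigma$.

Put $N'=L\lceil(L+2)/\ell\rceil$. At most $N'$ vertices are in permitted positions, and each has at most two moves, so $\|M\|\le2N'$. Therefore
$$\langle\sigma|e^{X_{\Lambda_L}}|\sigma\rangle\le e^{2N'}\prod_{\text{vertices }x\in\Lambda_L}p(c_x)^{-1}.$$

Group the configurations in (7) by their *pattern*, meaning the vertices in $\Lambda_L$ together with their code words. Code words occupy disjoint sets, so a pattern has probability at most $\prod p(c_x)$. A horizontal interval of $\ell$ sites contains at most one vertex, so there are at most $(1+30\ell)^{N'}$ patterns. Hence
$$\limsup_{L\not\equiv1}L^{-2}\log\omega(e^{X_{\Lambda_L}})\le\frac{2+\log(1+30\ell)}\ell .\tag{8}$$

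### 6.3 Lower bound when $L=k\ell+1$

Place vertices at the sites $(1+i\ell,1+j)$, for $0\le i\le k$ and $0\le j<L$, and label them $(i,j)$. There are $N=(k+1)L$ of them, and their code words cover $\Lambda_L$. Fill all remaining sites with 0. This creates no further vertices, because every code word contains a 1.

Let $\nu$ be the 2-adic valuation, with $\nu(0)=\infty$. Assign types as follows.

- The vertex $(0,0)$ is a $\mathsf{root}$, $(k,0)$ is a $\mathsf{tip}$, and the other $(i,0)$ are $\mathsf{trunk}$s.
- For $j\ge1$, the vertex $(i,j)$ is $\mathsf{west}$ if $\nu(j)\ge\nu(i)$, and $\mathsf{south}$ otherwise.

Let $\sigma_\eta$ be this configuration with all heights equal to $\eta$. Its edges form a spanning tree rooted at $(0,0)$. Every vertex is active and permitted with sign $+$, so $M$ has nonnegative entries on its class.

**Counting orderings.** Let $n_v$ be the number of descendants of a vertex $v$, including $v$ itself. The quantity $\max(\nu(i),\nu(j))$ does not decrease along an edge towards the root.

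Let $v=(i,j)$ with $i,j\ge1$, and put $s=\max(\nu(i),\nu(j))$. No descendant of $v$ has a coordinate divisible by $2^{s+1}$. The descendants form a connected set, so $n_v\le4^{s+1}$.

Now use $s\le\nu(i)+\nu(j)$ and $\sum_{i=1}^k\nu(i)\le k$, together with the trivial bound $n_v\le N$ on the two axes. This gives
$$\prod_vn_v\le64^NN^{k+L}.$$
By the hook formula for rooted trees [K, §5.1.4], exactly $N!/\prod_vn_v$ orderings of the vertices place parents before children. Equally many place children before parents.

**Raising the heights.** If $\eta$ is even, raising each vertex once, parents first, is a sequence of moves from $\sigma_\eta$ to $\sigma_{\eta+1}$. If $\eta$ is odd, the same is true with children first. Keeping only the $N$-th term of the exponential series, we get for $0\le\eta\le4$
$$\langle\sigma_{\eta+1}|e^{M/20}|\sigma_\eta\rangle\ge\frac{20^{-N}}{\prod_vn_v}\ge1280^{-N}N^{-(k+L)}.$$

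On this class, $X_{\Lambda_L}=\zeta N+M+U$, where $U\ge0$ is diagonal and equals $BN$ at $\sigma_5$. Both $M$ and $U$ have nonnegative entries. Split the unit time interval into five steps of length $1/20$ leading from $\sigma_0$ to $\sigma_5$, a stay of length $1/2$ at $\sigma_5$, and five steps back. This gives
$$\langle\sigma_0|e^{X_{\Lambda_L}}|\sigma_0\rangle\ge e^{\zeta N+BN/2}\,1280^{-10N}N^{-10(k+L)}.$$
Since $p(\sigma_0)=e^{-\zeta N-O(L)}$ and $N/L^2\to1/\ell$, formula (7) yields
$$\liminf_{L\equiv1}L^{-2}\log\omega(e^{X_{\Lambda_L}})\ge\frac{B/2-10\log1280}\ell .\tag{9}$$

### 6.4 Conclusion

The number $B$ grows linearly in $\ell=2m$. For large $m$, the right side of (9) therefore exceeds that of (8), and $L^{-2}\log\omega(e^{X_{\Lambda_L}})$ does not converge. The laws of $L^{-2}X_{\Lambda_L}$ are supported in a fixed compact interval, so by Varadhan's lemma any LDP would force convergence. $\square$

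**Remark.** The same example shows that one-site observables can violate the full LDP in finite-volume Gibbs states outside the high-temperature regime. Take $Y=\log\rho$, and let $\omega_L$ be the Gibbs state on $\Lambda^+$ with Hamiltonian $-X_{\Lambda_L}$ at inverse temperature 1. Then
$$\omega_L(e^{Y_{\Lambda_L}})=e^{O(L)}\,\frac{\omega(e^{X_{\Lambda_L}})}{\operatorname{Tr}_{\Lambda^+}e^{X_{\Lambda_L}}}.$$
The pressure exists, so $L^{-2}\log\omega_L(e^{Y_{\Lambda_L}})$ does not converge.
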